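# Equilibrium Glauber dynamics of mean-field spin glasses at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Glauber dynamics started from the Gibbs measure in the Ising mixed $p$-spin model, for every mixture, temperature and external field. We prove that the spin autocorrelation converges to the unique solution of a one-spin equation of Sompolinsky–Zippelius type, and we compute its long-time limit from the Parisi measure. In the Sherrington–Kirkpatrick model this limit, the Edwards–Anderson parameter, equals the largest point in the support of the Parisi measure. In the pure $p$-spin model, for every $p\ge3$, it jumps from zero exactly at the predicted dynamical temperature. Between the dynamical and static temperatures, the plateau lasts for a time exponential in the system size.

## 1. Introduction

Edwards and Anderson [EA] defined the spin glass order parameter dynamically, as
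$$\lim_{t\to\infty}\lim_{N\to\infty}\mathbb E\,\sigma_i(0)\sigma_i(t)$$
for a system in equilibrium. Two predictions about this quantity are central to the physical theory. In the Sherrington–Kirkpatrick (SK) model, it should be the top of the support of the Parisi measure. In the $p$-spin model, it should jump at a temperature strictly above the static transition [KT].

Both predictions concern dynamics started from a Gibbs sample, which depends on the disorder. This difficulty motivated the work of Dembo and Subag [DS1] on spherical models. We resolve it for equilibrium dynamics of Ising spins, with no assumption on replica symmetry breaking (RSB), and prove both predictions.

### 1.1. The model

Fix $h\ge0$ and coefficients $b_p\ge0$, $p\ge2$, not all zero, with $\sum_p2^pb_p^2<\infty$. The temperature is absorbed into $b$. On $\{\pm1\}^N$ let
$$H_N(\sigma)=\sum_{p\ge2}b_p\Big(\frac{p!}{N^{p-1}}\Big)^{1/2}\sum_{|S|=p}g_S\prod_{i\in S}\sigma_i,\qquad G_N(\sigma)=\frac{e^{H_N(\sigma)+h\sum_i\sigma_i}}{Z_N},$$
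where the $g_S$ are independent standard Gaussians. Put $\xi(q)=\sum_pb_p^2q^p$ and $R(\sigma,\sigma')=\sigma\cdot\sigma'/N$. The covariance of $H_N$ is $N\xi(R)+O(1)$.

In Glauber dynamics, each spin is resampled at rate one from its conditional law under $G_N$. We take $\sigma(0)\sim G_N$ and set
$$C_N(t)=\mathbb E\,R(\sigma(0),\sigma(t)).$$

For a probability measure $\mu$ on $[0,1]$, let $\Phi$ solve
$$\partial_q\Phi=-\tfrac12\xi''(q)\big(\Phi_{xx}+\mu[0,q]\,\Phi_x^2\big),\qquad \Phi(1,x)=\log\cosh x.$$
Define
$$dX_q=\xi''(q)\,\mu[0,q]\,\Phi_x(q,X_q)\,dq+\sqrt{\xi''(q)}\,dB_q,\quad X_0=h,\qquad \Gamma(q)=\mathbb E\,\Phi_x(q,X_q)^2.$$
The *Parisi measure* is the unique minimizer of
$$\mathcal P(\mu)=\log2+\Phi(0,h)-\tfrac12\int_0^1q\,\xi''(q)\,\mu[0,q]\,dq.$$
Unless stated otherwise, $\mu$ denotes this minimizer. Set
$$q_*=\max\operatorname{supp}\mu,\qquad q_d=\max\{q\in[0,1]:\Gamma(q)=q\}.$$
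As recalled in Section 2, $q_*\le q_d<1$.

### 1.2. The effective spin

Let $\mathcal M$ be the set of Laplace transforms of finite positive measures on $[0,\infty)$. Let
$$\mathcal C_q=\{C\in\mathcal M:\ C(0)=1,\ C\ge q\},\qquad \theta(x)=\frac{e^x}{2\cosh x}.$$

Given $x\in\mathbb R$ and $K\in\mathcal M$, take three independent objects:

- a centered Gaussian process $\zeta$ with covariance $K(|t-s|)$;
- the points $t_1<t_2<\cdots$ of a rate-one Poisson process, with $t_0=0$;
- a sign $s_0$, equal to $\pm1$ with probability $\theta(\pm x)$.

Successively choose $s_j=\pm1$ with probability $\theta(\pm u_j)$, where
$$u_j=x+\zeta(t_j)+K(0)s_{j-1}-\sum_{l=1}^{j-1}K(t_j-t_l)(s_l-s_{l-1}).\tag{1}$$
Put $\varepsilon(t)=s_j$ on $[t_j,t_{j+1})$ and $S_{x,K}(t)=\mathbb E\,\varepsilon(0)\varepsilon(t)$. For $C\in\mathcal C_{q_*}$ define
$$\mathcal TC=\mathbb E\,S_{X_{q_*},\ \xi'(C)-\xi'(q_*)}.$$
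The kernel here belongs to $\mathcal M$ because $\xi'$ has nonnegative coefficients.

### 1.3. Results

**Theorem 1 (the limiting dynamics).** For every $b$ and $h$, the equation $C=\mathcal TC$ has a unique solution in $\mathcal C_{q_*}$. For every $T<\infty$,
$$\lim_{N\to\infty}\ \sup_{t\le T}\ \mathbb E\,\big|R(\sigma(0),\sigma(t))-C(t)\big|=0.$$

**Theorem 2 (the Edwards–Anderson parameter).** For every $b$ and $h$,
$$\lim_{t\to\infty}C(t)=q_d.$$
The relaxation time $\int_0^\infty(C(t)-q_d)\,dt$ is finite if and only if $\xi''(q_d)\,\mathbb E\operatorname{sech}^4X_{q_d}<1$.

**Theorem 3 (SK model).** Let $\xi(q)=\beta^2q^2/2$. For all $\beta>0$ and $h\ge0$,
$$\lim_{t\to\infty}\lim_{N\to\infty}C_N(t)=\max\operatorname{supp}\mu.$$
The relaxation time is infinite whenever $\mu$ is not a point mass.

Throughout, $Z$ is a standard Gaussian and $\psi(s)=\mathbb E\tanh^2(s+\sqrt sZ)$.

**Theorem 4 (the dynamical glass transition).** Let $p\ge3$, $\xi(q)=\beta^2q^p/2$ and $h=0$. Set
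$$\beta_d^2=\frac2p\min_{s>0}\frac{s}{\psi(s)^{p-1}},\qquad \beta_c=\sup\{\beta:\mu=\delta_0\}.$$
Then $\beta_d<\beta_c$, and the following hold.

1. If $\beta<\beta_d$, then $C(\infty)=0$ and $C$ is integrable.
2. If $\beta\ge\beta_d$, then $C(\infty)=q_d>0$. For $\beta\le\beta_c$, this is the largest root of $q=\psi(\xi'(q))$.
3. If $\beta_d<\beta\le\beta_c$, there is $c>0$ such that $C_N(t_N)\to q_d$ whenever $t_N\to\infty$ and $t_N\le e^{cN}$.

We do not treat quenches or aging, and the exponential lifetime is proved only when $\mu=\delta_0$.

### 1.4. Previous work

Dynamical limits from initial conditions independent of the disorder were obtained in [BG, G, BDG, DGPZ]. For Gibbs initial conditions, the strongest results are those of Dembo and Subag [DS1, DS2]. They derive the limit for spherical models that are either replica symmetric, or generic and strictly 1-RSB. Their conditioning theorem covers finitely many levels of RSB and leaves Ising spins open.

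For the SK model, functional inequalities give decay of correlations within the replica symmetric phase; see for example [M, BER]. Equations of the type $C=\mathcal TC$ originate with Sompolinsky and Zippelius [SZ]. Szamel [Sz] recently gave a nonrigorous cavity derivation for SK Glauber dynamics at and above the critical temperature. To my knowledge, even the existence of $\lim_NC_N(t)$ was open in the spin glass phase.

For the Ising $p$-spin model, shattering and slow relaxation were known for large $p$ [GJK], down to the leading-order asymptotics of $\beta_d$ [E]. For fixed $p$ they were known in an unspecified interval below $\beta_c$ [AES]. Theorem 4 gives the exact threshold for equilibrium relaxation for every $p$.

### 1.5. Method

Like [DS1], we condition on the Gibbs sample. We use only one property of the conditional law of the disorder: it is strongly log-concave at every temperature. A related observation is used for a static problem in [V]. Log-concavity makes dynamical overlaps concentrate and depend continuously on $b$. A cavity computation then identifies their limit.

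Below, $A$ and $c$ are positive constants independent of $N$, which may change from line to line. We write $\|b\|^2=\sum_pp^4b_p^2$.

## 2. Static input

We use the following standard results.

**(S1)** [T, P1, P2, AC1, AC2]. The free energy $N^{-1}\mathbb E\log Z_N$ converges to $\mathsf F(\xi,h)=\min\mathcal P$. The function $\Phi(q,\cdot)$ is even, with $|\Phi_x|\le1$ and $0\le\Phi_{xx}\le1$, and $\Gamma$ is $C^1$. The objects $\Phi$, $\Phi_x$ and $X$ depend continuously on $b$ and on the measure. By uniqueness, the Parisi measure is therefore continuous in $(b,h)$. Moreover,
$$\partial_{b_p}\mathsf F=b_p\Big(1-\int q^p\,d\mu\Big),\qquad\partial_h\mathsf F=\Phi_x(0,h).$$
The second formula holds because $\mathsf F$ is convex in $h$ and is touched from above by $\mathcal P(\mu)$. It implies that $N^{-1}\sum_i\sigma_i\to\partial_h\mathsf F$ in probability.

**(S2)** [JT, Ch]. A measure is the Parisi measure if and only if it is supported on the maximizers of
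$$W(q)=\tfrac12\int_0^q\xi''(s)(\Gamma(s)-s)\,ds,$$
where $\Gamma$ is computed from that measure. Since $\Gamma(1)<1$, it follows that $q_*<1$, $\Gamma(q_*)=q_*$ and $\Gamma'(q_*)\le1$.

**(S3)** (Cole–Hopf.) If $\mu[0,\cdot]=m$ on $[q,q')$, the transition density of $X$ from $(q,x)$ to $(q',y)$ is the $\mathcal N(x,\xi'(q')-\xi'(q))$ density multiplied by $e^{m(\Phi(q',y)-\Phi(q,x))}$. For $q\ge q_*$ we have $\Phi(q,x)=\log\cosh x+\frac12(\xi'(1)-\xi'(q))$, so
$$\Gamma(q)=\mathbb E\tanh^2X_q,\qquad\Gamma'(q)=\xi''(q)\,\mathbb E\operatorname{sech}^4X_q.\tag{2}$$

**(S4)** [P1, Chapter 2 and Section 3.7]. Call $b$ *generic* if every $b_p$ is positive. Let $b$ be generic and $\|b^N-b\|\to0$. In the $N$-spin model with coefficients $b^N$, the overlaps of independent Gibbs samples converge in law to the Ruelle array $(R_{\ell\ell'})_{\ell\ne\ell'}$ of $\mu$. This array is exchangeable, has entries of law $\mu$, and depends continuously on $\mu$. It is positive semidefinite when its diagonal is set to $q_*$. For finitely supported $\mu$, it is the overlap array of the Ruelle cascade.

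These results are usually stated for fixed coefficients and Hamiltonians with repeated indices. Our covariances differ from those by $o(N)$, so the limiting free energies agree. Statement (S4) follows from differentiability of this limit and Gaussian integration by parts, through the Ghirlanda–Guerra identities, so it is also unaffected.

Given the Ruelle array with diagonal $q_*$, let $(y_\ell)_{\ell\ge0}$ be Gaussian with mean $h$ and covariance $\xi'(R_{\ell\ell'})$. By exchangeability, $Y=\lim_n n^{-1}\sum_{\ell=1}^n\cosh y_\ell$ exists. We need the following known identity (compare [AJ]).

**Lemma 2.1.** For bounded smooth $f$, $\ \mathbb E[f(y_0)\cosh(y_0)/Y]=\mathbb Ef(X_{q_*})$.

*Proof.* Suppose first that $\mu$ has finite support, with cascade weights $v_\alpha$. The cascade recursion [P1, Theorem 2.9] says that $\mathbb E\log\sum_\alpha v_\alpha e^{F(y_\alpha)}$ is the value at $(0,h)$ of the solution of the Parisi equation with terminal condition $F$ at time $q_*$. Take $F=\log\cosh+uf$ and differentiate at $u=0$. Each Cole–Hopf step differentiates to the kernel in (S3), which gives the identity.

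In general, approximate $\mu$ by finitely supported measures with the same $q_*$. Since $\cosh\ge1$, replacing $Y$ by an average of $n$ terms costs $O(n^{-1/2})$ uniformly. Both sides therefore pass to the limit. ∎

## 3. The effective equation and Theorem 2

**Lemma 3.1.** For $t\le T$,
$$|S_{x,K}(t)-S_{\tilde x,\tilde K}(t)|\le A_T\Big(|x-\tilde x|+|K(0)-\tilde K(0)|+\int_0^t|K-\tilde K|\Big).$$

*Proof.* Condition on the Poisson points $t_1,\dots,t_n$ in $[0,t]$. The probability of $(s_0,\dots,s_n)$ is
$$\theta(s_0x)\,\mathbb E\prod_{j=1}^n\theta(s_ju_j).\tag{3}$$
The first and second partial derivatives of the product are bounded by one. By Gaussian interpolation, changing $(x,K)$ to $(\tilde x,\tilde K)$ changes (3) by at most
$$(n+1)|x-\tilde x|+3\sum_{1\le l\le j\le n}|K-\tilde K|(t_j-t_l).$$
Given $n$, the unordered points are independent and uniform, so the distance between two of them has density at most $2/t$. Sum over the $2^{n+1}$ sign sequences and average over $n$. ∎

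**Lemma 3.2.** If $q\ge q_*$ and $C\in\mathcal C_q$, then $\mathcal TC=\mathbb E\,S_{X_q,\ \xi'(C)-\xi'(q)}$.

*Proof.* Let $v=\xi'(q)-\xi'(q_*)>0$. By (1), adding the constant $v$ to the kernel has the effect of replacing $x$ by $x'=x+\sqrt vZ+vs_0$ in every $u_j$. The joint density of $(x',s_0)$ is
$$\theta(s_0x)\frac{e^{-(x'-x-vs_0)^2/2v}}{\sqrt{2\pi v}}=\theta(s_0x')\cdot\frac{e^{-v/2}\cosh x'}{\cosh x}\,\frac{e^{-(x'-x)^2/2v}}{\sqrt{2\pi v}}.$$
By (S3), the factor multiplying $\theta(s_0x')$ is the transition density of $X$ from $q_*$ to $q$. ∎

**Lemma 3.3.** Let $K\in\mathcal M$ with $K(\infty)=0$. Put $m=\tanh x$ and $\chi=1-m^2$. For $\omega>0$ put
$$\hat K=\int_0^\infty e^{-\omega t}K(t)\,dt,\qquad I_x=\int_0^\infty e^{-\omega t}\big(S_{x,K}(t)-m^2\big)\,dt.$$
Then $S_{x,K}\in\mathcal M$, $S_{x,K}(\infty)=m^2$, and
$$I_x\ge\chi+\chi^2\hat K-\omega(1+\hat K)^2.\tag{4}$$
For each $\eta\in(0,1)$ there is $A_\eta$, independent of $x$ and $\omega$, such that
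$$(1-\eta)\sqrt{I_x}\le A_\eta+\sqrt{(\chi^2+3\sqrt\eta)\hat K}.\tag{5}$$

*Proof.* Choose $\delta>0$ such that the measure representing $K$ gives mass at most $\eta$ to $[0,\delta)$. We first treat finite sums $K(t)=\sum_aw_ae^{-\lambda_at}$ with $w_a,\lambda_a>0$, and obtain a constant $A_\eta$ depending only on $\delta$ and $K(0)$.

*Markov representation.* Let
$$dy_a=-\lambda_a(y_a-w_a\varepsilon)\,dt+\sqrt{2\lambda_aw_a}\,dB_a,$$
and resample $\varepsilon$ at rate one with probabilities $\theta(\pm(x+\sum_ay_a))$. This process is reversible for the law in which $\mathbb E\varepsilon=m$ and, given $\varepsilon$, the $y_a$ are independent $\mathcal N(w_a\varepsilon,w_a)$. Solving the linear equations shows that, in stationarity, the field at the update times is (1).

Thus $S_{x,K}$ is the autocorrelation of a reversible process. In particular $S_{x,K}\in\mathcal M$ and $S_{x,K}\ge m^2$. The Dirichlet form is
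$$\mathcal E(F)=\mathbb E\operatorname{Var}(F\mid y)+\sum_a\lambda_aw_a\,\mathbb E(\partial_aF)^2.$$
We have $I_x=\|\varepsilon-m\|_-^2$ for the resolvent norm
$$\|f\|_-^2=\sup_F\big\{2\,\mathbb E fF-\omega\,\mathbb EF^2-\mathcal E(F)\big\}.$$

*Lower bound.* Take $F=\varepsilon+\chi\sum_ay_a/(\lambda_a+\omega)$, minus its mean. Then
$$\mathbb E(\varepsilon-m)F=\chi+\chi^2\hat K,\qquad \omega\,\mathbb EF^2+\mathcal E(F)\le\chi+\chi^2\hat K+\omega\chi(1+\chi\hat K)^2.$$
This gives (4).

*Upper bound.* Let $y'$ be the coordinates with $\lambda_a<\delta$, let $z'$ be their sum, and let $y''$ be the remaining coordinates. Put $u=\mathbb E[\varepsilon\mid y']=\tanh(x+z')$. Write $\varepsilon-m=f_1+f_2+f_3$, where
$$f_1=\varepsilon-u,\qquad f_2=u-\mathbb E[u\mid\varepsilon],\qquad f_3=\mathbb E[u\mid\varepsilon]-m.$$

Since $\tanh$ is increasing and 1-Lipschitz, $f_3$ is $\varepsilon-m$ times a number in $[0,\eta]$. Hence $\|f_3\|_-\le\eta\sqrt{I_x}$.

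Dropping the first term of $\mathcal E$ increases $\|\cdot\|_-$ and freezes $\varepsilon$. With $\varepsilon$ frozen, $z'$ is a stationary Gaussian process whose covariance lies between $0$ and $K$. The Hermite expansion gives
$$\|f_2\|_-^2\le\hat K\,\mathbb E\operatorname{sech}^4(x+z')\le(\chi^2+3\sqrt\eta)\hat K.$$
The last step uses $\mathbb Ez'^2\le2\eta$ and the fact that $\operatorname{sech}^4$ is 2-Lipschitz.

For $f_1$, condition on $y'$. Let $p_\pm$ be the conditional probabilities of $\varepsilon=\pm1$, and let $\gamma_\pm$ be the corresponding laws of $y''$. Put $F_\pm=F(\pm1,y)$ and $\bar F_\pm=\int F_\pm\,d\gamma_\pm$. Then
$$\mathbb E[f_1F\mid y']=2p_+p_-(\bar F_+-\bar F_-).$$
The measure $\gamma_+\wedge\gamma_-$ has mass at least $\alpha=2\,\mathbb P(Z>\sqrt{K(0)})$. Therefore
$$\alpha|\bar F_+-\bar F_-|\le\sum_\pm\int|F_\pm-\bar F_\pm|\,d\gamma_\pm+\int|F_+-F_-|\,d(\gamma_+\wedge\gamma_-).$$
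Bound the sum by the Gaussian Poincaré inequality, and the last term by
$$p_+p_-\int(F_+-F_-)^2\,d(\gamma_+\wedge\gamma_-)\le\mathbb E[\operatorname{Var}(F\mid y)\mid y'].$$
We get $|\mathbb Ef_1F|\le A_\eta\,\mathcal E(F)^{1/2}$ with $A_\eta=(1+2\delta^{-1/2})/\alpha$. Hence $\|f_1\|_-\le A_\eta$, and (5) follows from the triangle inequality.

*General $K$.* Approximate its measure by finitely supported measures with the same total mass and the same mass below $\delta$. By Lemma 3.1, everything proved so far passes to the limit. Finally, multiply (5) by $\sqrt\omega$ and let $\omega\downarrow0$. Since $\omega\hat K\to0$, this gives $S_{x,K}(\infty)=m^2$. ∎

**Proposition 3.4.** The map $\mathcal T$ has a unique fixed point in $\mathcal C_{q_*}$. This fixed point satisfies the conclusions of Theorem 2.

*Proof.* The iteration below follows an idea from mode-coupling theory [GS]. By Lemma 3.2 with $q=C(\infty)$, and Lemma 3.3,
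$$\mathcal TC\in\mathcal M,\qquad(\mathcal TC)(\infty)=\Gamma(C(\infty)).\tag{6}$$
The function $\Gamma$ is nondecreasing on $[q_*,1]$ and fixes $q_*$ and $q_d$. So $\mathcal T$ preserves both $\mathcal C_{q_*}$ and $\mathcal C_{q_d}$. These sets are closed under locally uniform convergence.

All the kernels have the same value at zero. Lemma 3.1 therefore gives $|\mathcal TC-\mathcal T\tilde C|(t)\le A\int_0^t|C-\tilde C|$ on $[0,T]$, and hence
$$\sup_{[0,T]}|\mathcal T^nC-\mathcal T^n\tilde C|\le(AT)^n/n!.\tag{7}$$
Thus there is a unique fixed point $C$, and it lies in $\mathcal C_{q_d}$. By (6), $C(\infty)$ is a fixed point of $\Gamma$, so $C(\infty)=q_d$.

Now take $x=X_{q_d}$ and $K=\xi'(C)-\xi'(q_d)$ in Lemma 3.3, and put
$$I(\omega)=\mathbb EI_x=\int_0^\infty e^{-\omega t}(C(t)-q_d)\,dt.$$
By convexity, $\xi''(q_d)I\le\hat K\le\xi''(1)I$. If $I(0)<\infty$, then (2) and (4) give
$$I(0)\ge1-q_d+\Gamma'(q_d)I(0),$$
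so $\Gamma'(q_d)<1$.

Conversely, since $C(t)\to q_d$, we have $\hat K\le(\xi''(q_d)+\eta)I+A'_\eta$ uniformly in $\omega$. By (5) and Minkowski's inequality,
$$(1-\eta)\sqrt I\le A''_\eta+\sqrt{(\mathbb E\chi^2+3\sqrt\eta)(\xi''(q_d)+\eta)\,I}.$$
If $\Gamma'(q_d)<1$, a small choice of $\eta$ bounds $I$ uniformly in $\omega$. ∎

## 4. Concentration at every temperature

For a function on the cube, $\partial_if$ is the derivative of its multilinear extension, that is, half the difference between its values at $\sigma_i=1$ and $\sigma_i=-1$.

Cauchy–Schwarz gives, at each point of the cube,
$$\operatorname{Var}H_N\le N\|b\|^2,\quad\operatorname{Var}(v\cdot\nabla H_N)\le\|b\|^2|v|^2,\quad\operatorname{Var}(u\cdot\nabla^2H_N\,v)\le\frac{\|b\|^2|u|^2|v|^2}N.\tag{8}$$
Take a union bound over the cube and over nets of the unit sphere. For every $D$ there is then an $A$ such that, with probability at least $1-e^{-DN}$,
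$$\max_\sigma\Big(\frac{|H_N|}N+\frac{|\nabla H_N|}{\sqrt N}+\|\nabla^2H_N\|_{\rm op}\Big)\le A\|b\|.\tag{9}$$
This also holds for coefficients of arbitrary sign.

For a measure proportional to $e^U$, the Glauber generator is
$$Lf=\sum_i(m_i-\sigma_i)\partial_if,\qquad m_i=\tanh\partial_iU.$$
The flip rates are $c_i=(1-\sigma_im_i)/2$. Write $P_t=e^{tL}$. The next lemma is a discrete Bakry–Émery computation.

**Lemma 4.1.** If $\max_\sigma\|\nabla^2U\|_{\rm op}\le\Lambda$, then $|\nabla P_tf|^2\le e^{At}P_t|\nabla f|^2$, with $A=A(\Lambda)$.

*Proof.* Put $J=\nabla^2U$ and $a_{ij}=\partial_jm_i$. Taylor's formula gives $|a_{ij}-(1-m_i^2)J_{ij}|\le J_{ij}^2$. The row and column sums of $(J_{ij}^2)$ are at most $\Lambda^2$, so $\|a\|_{\rm op}\le\Lambda+\Lambda^2$.

We also have $|a_{ij}|\le|J_{ij}|$ and $|a_{ij}|\le e^{4\Lambda}(1-m_i^2)|J_{ij}|\le4e^{4\Lambda}c_i|J_{ij}|$. Hence $\sum_ia_{ij}^2/c_i\le4\Lambda^2e^{4\Lambda}$.

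The product rule $\partial_j(uv)=u\,\partial_jv+v\,\partial_ju-2\sigma_j\partial_ju\,\partial_jv$ gives
$$\partial_jLf=L\partial_jf-\partial_jf+\sum_ia_{ij}(\partial_if-2\sigma_j\partial_i\partial_jf).$$
Since $L(u^2)-2uLu=4\sum_ic_i(\partial_iu)^2$, it follows that
$$\begin{aligned}L|\nabla f|^2-2\nabla f\cdot\nabla Lf&\ge-2\|a\|_{\rm op}|\nabla f|^2+4\sum_{i,j}\big[c_i(\partial_i\partial_jf)^2+a_{ij}\sigma_j\,\partial_jf\,\partial_i\partial_jf\big]\\&\ge-2\|a\|_{\rm op}|\nabla f|^2-\sum_{i,j}\frac{a_{ij}^2}{c_i}(\partial_jf)^2\ \ge\ -A|\nabla f|^2.\end{aligned}$$
Differentiate $s\mapsto P_s|\nabla P_{t-s}f|^2$ and apply Gronwall's inequality. ∎

Suppose $U$ is as in the lemma, $|\nabla f|\le N^{-1/2}$ and $t\le T$. The variance formula and Duhamel's formula give
$$P_t(f^2)-(P_tf)^2\le\frac AN,\qquad|P_tf-\tilde P_tf|\le\frac A{\sqrt N}\max_\sigma|\nabla U-\nabla\tilde U|.\tag{10}$$
Here $\tilde P_t$ is the semigroup for any other $\tilde U$. The second bound uses $|(L-\tilde L)u|\le|\nabla U-\nabla\tilde U|\,|\nabla u|$.

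**Proposition 4.2.** Let $\|b^N-b\|\to0$, and let $C_N$ be the autocorrelation for $b$. In the model with coefficients $b^N$,
$$\sup_{t\le T}\mathbb E\,|R(\sigma(0),\sigma(t))-C_N(t)|\to0.$$
Also, $N^{-1}\sum_ic_i(\sigma(0))$ is within $o(1)$ of its mean in $L^1$.

*Proof.* Condition on $\sigma(0)=\sigma$. Multiply configurations coordinatewise by $\sigma$, and replace $g_S$ by $g_S\prod_{i\in S}\sigma_i$. The chain now starts from $\mathbf 1=(1,\dots,1)$, the external field is the vector $\eta=h\sigma$, and the disorder has law
$$\nu_{b,\eta}(dg)\ \propto\ G_{b,\eta,g}(\mathbf 1)\,e^{-|g|^2/2}\,dg.$$
The function $\log G_{b,\eta,g}(\mathbf 1)$ is a linear function of $g$ minus a log-partition function, so it is concave. By the Bakry–Émery criterion, Lipschitz functions satisfy the standard Gaussian concentration inequality under $\nu_{b,\eta}$.

By Jensen's inequality, $\mathbb E\,G_{b,\eta,g}(\mathbf 1)\ge e^{-AN}$. So the density of $\nu_{b,\eta}$ with respect to the standard Gaussian is at most $e^{AN}$. Taking $D$ large, (9) holds with $\nu_{b,\eta}$-probability at least $1-e^{-N}$. All constants are uniform over bounded $\|b\|$, $|\eta_i|\le h$ and $t\le T$.

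Let $f(x)=N^{-1}\sum_ix_i$ and $F_{b,\eta}(g)=P_tf(\mathbf 1)$, and let $\bar F(b,\eta)$ be the $\nu_{b,\eta}$-mean of $F_{b,\eta}$. By (8), changing $g$ to $\tilde g$ changes $\nabla H_N$ by at most $\|b\|\,|g-\tilde g|$. By (10), $F_{b,\eta}$ is therefore $AN^{-1/2}$-Lipschitz on the set (9). Applying concentration to a bounded Lipschitz extension gives
$$\nu_{b,\eta}\big(|F_{b,\eta}-\bar F(b,\eta)|>\delta\big)\le Ae^{-cN\delta^2}.\tag{11}$$

Now compare two parameter values, and put $d=\|b-\tilde b\|+|\eta-\tilde\eta|_1/N$. Consider the event that (9) holds for $b$, $\tilde b$ and $b-\tilde b$. On this event,
$$|F_{b,\eta}-F_{\tilde b,\tilde\eta}|\le A\sqrt d,\qquad\frac{d\nu_{\tilde b,\tilde\eta}}{d\nu_{b,\eta}}\le2e^{ANd}.$$
The first bound is (10). The second holds because the Gibbs probabilities differ by a factor at most $e^{ANd}$ on the event, which has probability at least $1/2$ under both laws.

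Take $\delta$ to be a large multiple of $\sqrt{d+1/N}$. By (11) and the density bound, with positive $\nu_{\tilde b,\tilde\eta}$-probability this event holds and both functions are within $\delta$ of their respective means. Therefore
$$|\bar F(b,\eta)-\bar F(\tilde b,\tilde\eta)|\le A\sqrt{d+1/N}.\tag{12}$$

By permutation symmetry, $\bar F(b,h\sigma)$ depends on $\sigma$ only through $N^{-1}\sum_i\sigma_i$. By (S1), this average has the same deterministic limit under $b^N$ and under $b$. The first assertion now follows from (10), (11) and (12).

For the second assertion, note that $\partial_tF|_{t=0}=-2N^{-1}\sum_ic_i$. In the notation of Lemma 4.1, $L^2\sigma=(a-\mathrm{Id})(m-\sigma)$, so $|\partial_t^2F|\le A$ on the set (9). Thus
$$\Big|\frac2N\sum_ic_i-\frac{1-F}t\Big|\le At.$$
Let $N\to\infty$ and then $t\downarrow0$. ∎

## 5. The cavity argument and Theorem 1

**Proposition 5.1.** Let $b$ be generic, and suppose $C_N\to C$ locally uniformly along a subsequence. Then $C\in\mathcal C_{q_*}$, and $C_{N+1}\to\mathcal TC$ pointwise along that subsequence.

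*Proof.* Write a configuration of $N+1$ spins as $(\tau,\varepsilon)$. Then
$$H_{N+1}(\tau,\varepsilon)=H'(\tau)+\varepsilon z(\tau),\qquad z(\tau)=g'\cdot\varphi(\tau).$$
Here $H'$ is the $N$-spin Hamiltonian with coefficients $b_p(N/(N+1))^{(p-1)/2}$, the vector $g'$ is an independent standard Gaussian, and $\varphi$ is a deterministic vector-valued function. By direct computation and (8),
$$\varphi(\tau)\cdot\varphi(\tau')=\xi'(R(\tau,\tau'))+O(1/N),\qquad\Big|\sum_iv_i\partial_i\varphi\Big|^2\le\frac{A|v|^2}N.\tag{13}$$
The number $|\partial_i\varphi(\tau)|^2$ depends on neither $i$ nor $\tau$.

Let $G'$ be the Gibbs measure of $H'$ with field $h$. Let $L$, $P_t$, $c_i$ and $\mathcal E$ denote the generator, semigroup, rates and Dirichlet form of its Glauber dynamics. Take a stationary path $\tau(\cdot)$ of this dynamics and replicas $\tau^1,\tau^2,\dots$ from $G'$. These are conditionally independent given $H'$, and independent of $g'$. Define the vector-valued martingale
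$$M(t)=\varphi(\tau(t))-\varphi(\tau(0))-\int_0^tL\varphi(\tau(s))\,ds.$$
Put $k=\xi'(C)$. By Proposition 4.2, $k_N(t):=\mathbb E\,\varphi(\tau(0))\cdot\varphi(\tau(t))\to k(t)$.

**Step 1: inner products.** Run independent chains from $\tau(s)$ and $\tau(t)$ for times $u$ and $v$. By reversibility, their endpoints have the law of a stationary pair at time separation $u+v+|t-s|$. Proposition 4.2 and conditional expectation give
$$P_u\varphi(\tau(s))\cdot P_v\varphi(\tau(t))\to k(u+v+|t-s|)\quad\text{in }L^1,\tag{14}$$
locally uniformly in the four times.

For $w=\varphi(\tau^\ell)$, (13) gives $|\nabla(w\cdot\varphi)|^2\le A/N$. Hence
$$\mathbb E\big(w\cdot M(t)\big)^2+\mathbb E\big(w\cdot(\varphi(\tau(t))-\varphi(\tau(0)))\big)^2\le At/N.\tag{15}$$
Apply this successively to independent paths started from $\tau^1$ and $\tau^2$, and use (14). In probability,
$$\varphi(\tau^1)\cdot\varphi(\tau^2)=P_t\varphi(\tau^1)\cdot P_t\varphi(\tau^2)+o(1)\le k(2t)+o(1).$$
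By (S4), $\xi'(q_*)\le k(2t)$ for every $t$. Each $C_N$ belongs to $\mathcal M$ by reversibility, so $C\in\mathcal C_{q_*}$. Put $K=k-\xi'(q_*)$.

Next let $\varphi_\delta=\delta^{-1}\int_0^\delta P_u\varphi\,du$, and let $M_\delta$ be its martingale. Since $L\varphi_\delta=(P_\delta\varphi-\varphi)/\delta$, (14) shows that all inner products among the vectors $M_\delta(t)$ and $\varphi(\tau(s))$ converge to constants. By (13), $|L\varphi|\le A$. The spectral theorem then gives
$$\mathbb E|M(t)-M_\delta(t)|^2=2t\,\mathbb E\,\mathcal E(\varphi-\varphi_\delta)\le At\delta,\qquad\mathbb E|M(t)|^2\le At.$$
So all inner products among the $M(t)$ and $\varphi(\tau(s))$ are within $o(1)$ of their means in $L^1$. For $r\le r'\le t$,
$$\mathbb E\,\varphi(\tau(t))\cdot(M(r')-M(r))=2\big(k_N(t-r')-k_N(t-r)\big),\tag{16}$$
because $\mathbb E\,\varphi(\tau(t))\cdot L\varphi(\tau(s))=k_N'(t-s)$ for $s\le t$. For $t\le r\le r'$, the left side of (16) is zero.

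**Step 2: changing the rates.** Let $\Delta_i=-2\tau_i\partial_iz$ be the change in $z$ when spin $i$ flips. In the full system this flip has rate
$$\frac{c_ie^{\varepsilon\Delta_i}}{1-c_i+c_ie^{\varepsilon\Delta_i}}.$$
Replace this rate by $c_ie^{\varepsilon\Delta_i/2}$ whenever $|\Delta_i|\le N^{-1/4}$. The new chain is still reversible for $G_{N+1}$, and each rate changes by a factor $1+O(N^{-1/4})$.

Let $Q_t,\tilde Q_t$ be the old and new semigroups, with Dirichlet forms $\mathcal D,\tilde{\mathcal D}$. Then
$$\langle\varepsilon,(Q_t-\tilde Q_t)\varepsilon\rangle=\int_0^t(\tilde{\mathcal D}-\mathcal D)(Q_s\varepsilon,\tilde Q_{t-s}\varepsilon)\,ds=O(N^{-1/4}).$$
The last bound follows from Cauchy–Schwarz and $\int_0^\infty\mathcal D(Q_s\varepsilon)\,ds\le\frac12$, together with the same estimate for the new chain. By symmetry, $C_{N+1}(t)=\mathbb E\,\varepsilon(0)\varepsilon(t)$. We may therefore compute its limit using the new chain.

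**Step 3: the likelihood ratio.** Condition on the update times $t_1<\dots<t_n$ of the last spin in $[0,t]$, and put $t_0=0$. Fix signs $s=(s_0,\dots,s_n)$. Write $z_j=z(\tau(t_j))$ and $\mathcal Z=\sum_\tau G'(\tau)\cosh(h+z(\tau))\ge1$. The probability that the last spin takes the successive values $s_0,\dots,s_n$ is
$$\Pi_N(s)=\mathbb E\bigg[\frac{e^{s_0(h+z_0)}}{2\mathcal Z}\,\mathcal L\,\prod_{j=1}^n\theta\big(s_j(h+z_j)\big)\bigg].\tag{17}$$
Here $\mathcal L$ is the likelihood ratio on $[0,t_n]$ of the new rates, with $\varepsilon=s_l$ on $[t_l,t_{l+1})$, against the rates $c_i$.

The reference path visits $O(N)$ states in expectation. At each of them, $\Delta_i$ is Gaussian with variance $O(1/N)$. So with probability tending to one, all $|\Delta_i|\le N^{-1/4}$ along the path. Expanding the likelihood ratio of the jump processes gives
$$\log\mathcal L=U-\frac18\int_0^{t_n}\sum_ic_i\Delta_i^2\,du+o_{\mathbb P}(1),\qquad U=\frac12\sum_{l<n}s_l\,g'\cdot\big(M(t_{l+1})-M(t_l)\big).$$

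The sum $\sum_ic_i\Delta_i^2$ is a nonnegative quadratic form in $g'$. By (13), its matrix has operator norm $O(1/N)$. Its trace is a bounded deterministic multiple of $N^{-1}\sum_ic_i$. By Proposition 4.2, the sum is therefore within $o(1)$ of its mean in $L^1$. Since $\mathbb EU^2=\frac14\mathbb E\int_0^{t_n}\sum_ic_i\Delta_i^2\,du$, we obtain
$$\log\mathcal L=U-\tfrac12\mathbb EU^2+o_{\mathbb P}(1).$$

**Step 4: the limit.** Pass to a further subsequence along which the bounded sequence $\mathbb EU^2$ converges. Conditionally on everything except $g'$, the variables $U$, $z_j$ and $z^\ell=z(\tau^\ell)$ are centered Gaussian.

By Step 1 and (S4), they converge in law to a family that is Gaussian given the Ruelle array, with index $0$ corresponding to $\tau(0)$. In the limit we can write
$$h+z_j=y_0+\zeta(t_j),\qquad h+z^\ell=y_\ell+\zeta^\ell.$$
Here $y$ is as in Lemma 2.1, $\zeta$ has covariance $K$, and the $\zeta^\ell$ are independent $\mathcal N(0,K(0))$ variables. These three families are independent. The limit of $U$ has deterministic conditional variance. By (15) and (16), its conditional covariances are
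$$\operatorname{Cov}(U,z^\ell)=0,\qquad\operatorname{Cov}(U,z_j)=d_j:=\sum_{l<j}s_l\big(K(t_j-t_{l+1})-K(t_j-t_l)\big).$$

The average of $\cosh(h+z^\ell)$ over $m$ replicas approximates $\mathcal Z$ with mean square error $O(1/m)$, uniformly in $N$. Thus $\mathcal Z$ converges, jointly with the other variables, to $e^{K(0)/2}Y$.

We evaluate the limiting version of (17) by two Gaussian shifts. The factor $e^{U-\mathbb EU^2/2}$ shifts $z_j$ by $d_j$ and leaves $z_0$ and $\mathcal Z$ unchanged. The first factor in (17) then equals
$$\theta(s_0y_0)\,\frac{\cosh y_0}Y\,e^{s_0\zeta(0)-K(0)/2},$$
and the exponential shifts $\zeta(t_j)$ by $s_0K(t_j)$. Summation by parts gives
$$s_0K(t_j)+d_j=K(0)s_{j-1}-\sum_{l=1}^{j-1}K(t_j-t_l)(s_l-s_{l-1}).$$
By Lemma 2.1, the limiting expression $\Pi(s)$ is exactly (3), averaged over $x=X_{q_*}$.

Fatou's lemma gives $\liminf\Pi_N(s)\ge\Pi(s)$ for each $s$. Both $\Pi_N$ and $\Pi$ sum to one, so $\Pi_N\to\Pi$. Averaging $s_0s_n$ over the signs and the update times proves the proposition. ∎

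**Proof of Theorem 1.** Existence and uniqueness are in Proposition 3.4. By Proposition 4.2, it remains to show that $C_N$ converges locally uniformly to the fixed point.

Suppose first that $b$ is generic. The functions $C_N$ are 1-Lipschitz, since they belong to $\mathcal M$ and $-C_N'(0)=\mathbb E(1-m_1^2)\le1$. Their set $\mathcal S$ of subsequential limits is therefore nonempty. Proposition 5.1 gives $\mathcal S\subset\mathcal C_{q_*}$. Given a limit along $N_j$, extract a limit along $N_j-1$; this shows $\mathcal S\subset\mathcal T\mathcal S$. Hence $\mathcal S\subset\mathcal T^n\mathcal S$ for every $n$, and (7) shows that $\mathcal S$ consists of the fixed point alone.

For general $b$, put $b^{(n)}_p=b_p+2^{-p}/n$, and let $C^{(n)}$ be the corresponding limit. Proposition 4.2 and a diagonal argument give
$$\lim_{n\to\infty}\limsup_{N\to\infty}\sup_{[0,T]}|C_N-C^{(n)}|=0.$$
So $C_N$ and $C^{(n)}$ converge locally uniformly to a common function $C$.

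Along a subsequence, $q_*^{(n)}\to\bar q$. The Parisi measures converge, so $\bar q\ge q_*$. Also $C\in\mathcal C_{\bar q}$. By (S1) and Lemma 3.1, the fixed-point equations pass to the limit:
$$C=\mathbb E\,S_{X_{\bar q},\ \xi'(C)-\xi'(\bar q)}.$$
By Lemma 3.2, this says $C=\mathcal TC$. ∎

Together with Proposition 3.4, this also proves Theorem 2.

## 6. The SK model: proof of Theorem 3

A Gaussian change of measure and the Fourier transform of $\operatorname{sech}$ give
$$1-\psi(s)=e^{-s/2}\,\mathbb E\operatorname{sech}(\sqrt sZ)=\int_0^\infty e^{-s(1+k^2)/2}\operatorname{sech}(\pi k/2)\,dk.\tag{18}$$
Thus $\psi$ is increasing and strictly concave, with $\psi(0)=0$. We also use the standard identities
$$\psi(s)=\mathbb E\tanh(s+\sqrt sZ),\qquad\psi'(s)=\mathbb E\operatorname{sech}^4(s+\sqrt sZ).$$

By Theorem 2, we must show that $\Gamma(q)<q$ on $(q_*,1]$. Put $D(q)=\Gamma(q)-q\Gamma'(q)$ and $s=\beta^2q$. The use of $D$, and the comparison with reflected Brownian motion, are taken from Lopatto's analysis of gaps in the support [L2]. Above $q_*$ the required estimates are elementary.

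For $q\ge q_*$, (2) and Itô's formula give
$$D(q)=\mathbb E\big[\tanh^2X_q-s\operatorname{sech}^4X_q\big],\qquad\Gamma''(q)=\beta^4\,\mathbb E\big[4\operatorname{sech}^4X_q-6\operatorname{sech}^6X_q\big].$$
We claim that, for $q>q_*$:

- (i) if $s\le h$, then $D(q)>0$;
- (ii) if $s>h$, then $\Gamma''(q)<0$.

The bounds below do not depend on the measure. By (S1), it suffices to prove them for finitely supported measures on $[0,q_*]$.

Let $n_v(x,y)$ be the transition density of reflected Brownian motion on $[0,\infty)$. It is proportional to $e^{-(x^2+y^2)/2v}\cosh(xy/v)$, so it has monotone likelihood ratios. Consequently, both the forward and the backward transition kernels of this process are stochastically monotone. By (S3), the kernels of $|X|$ between successive atoms are the $n_v$ tilted by nondecreasing functions.

*Proof of (i).* The preceding facts show that $|X_q|$ stochastically dominates $|h+\sqrt sZ|$. When $h\ge s$, the latter dominates $|s+\sqrt sZ|$. The function $\tanh^2x-s\operatorname{sech}^4x$ increases in $|x|$. Hence
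$$D(q)\ge\psi(s)-s\psi'(s)>0.$$

*Proof of (ii).* Let $q_j$ be the atoms. Along a path with values $x_j$ at times $q_j$ and $x$ at time $q$, the tilts multiply to a constant times
$$\cosh x\,\prod_je^{-\mu(\{q_j\})\Phi(q_j,x_j)}.$$
Each factor in the product is nonincreasing on $[0,\infty)$. By monotonicity of the backward kernels, the density of $|X_q|$ has the form $\cosh x\cdot n_s(h,x)f(x)$, with $f$ nonincreasing.

For $h<s$, the function $n_s(h,x)/\cosh x$ is strictly decreasing. Two applications of Chebyshev's association inequality, with integrals over $[0,\infty)$, give
$$\frac{\mathbb E\operatorname{sech}^6X_q}{\mathbb E\operatorname{sech}^4X_q}\ge\frac{\int n_s(h,x)\operatorname{sech}^5x\,dx}{\int n_s(h,x)\operatorname{sech}^3x\,dx}>\frac{\int\operatorname{sech}^4x\,dx}{\int\operatorname{sech}^2x\,dx}=\frac23.$$
This proves (ii).

By (S2), $D(q_*)\ge0$. Since $D'=-q\Gamma''$, claims (i) and (ii) imply $D>0$ on $(q_*,1]$. So $\Gamma(q)/q$ is strictly decreasing there. Its limit as $q\downarrow q_*$ is at most one, again by (S2). Therefore $q_d=q_*$.

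Finally, suppose $\mu$ is not a point mass. Lopatto proved that its support is then a nondegenerate interval, for $h=0$ in [L1] and for $h>0$ in [L2]. By (S2), $\Gamma(q)=q$ on this interval, so $\Gamma'(q_*)=1$. By Theorem 2, the relaxation time is infinite. ∎

## 7. The exponential plateau and Theorem 4

In this section $h=0$. For the measure $\delta_0$, (S3) shows that $|X_q|$ has the law of $|\xi'(q)+\sqrt{\xi'(q)}Z|$. Hence $\Gamma(q)=\psi(\xi'(q))$.

**Proposition 7.1.** Suppose that $\mu=\delta_0$, and that $\Gamma(q)>q$ on $(r,q_d)$ for some $0<r<q_d$. Then there is $c>0$ such that $C_N(t_N)\to q_d$ whenever $t_N\to\infty$ and $t_N\le e^{cN}$.

*Proof.* Since $C_N$ is nonincreasing, Theorems 1 and 2 give $\limsup C_N(t_N)\le q_d$. For the lower bound we build a slow observable from a barrier in the Franz–Parisi potential, in the spirit of [EMS, AES].

**Step 1: a replica symmetric model with a field.** Put $\lambda=\xi'(q_d)$. We claim that $\delta_{q_d}$ is the Parisi measure of $\xi$ with external field $\lambda$. Let $\tilde X$ and $\tilde\Gamma$ be the objects associated with this candidate.

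Since $\tilde X_{q_d}\sim\mathcal N(\lambda,\lambda)$, we have $\tilde\Gamma(q)=\Gamma(q)\le q$ on $[q_d,1]$. For $q\le q_d$,
$$\tilde\Gamma(q)=\mathbb E\tanh Y_1\tanh Y_2,$$
where $Y_1,Y_2$ are jointly Gaussian with laws $\mathcal N(\lambda,\lambda)$ and covariance $\xi'(q)$. By the Hermite expansion, $\tilde\Gamma$ is convex on $[0,q_d]$. At $q_d$ it has value $q_d$ and slope $\Gamma'(q_d)\le1$, so $\tilde\Gamma(q)\ge q$ on $[0,q_d]$. The claim follows from (S2).

Let $\xi_u(q)=\xi(q)+uq^2$. By (S1), as $u\downarrow0$,
$$\mathsf F(\xi_u,\lambda)=\mathsf F(\xi,\lambda)+\tfrac u2(1-q_d^2)+o(u),\qquad\partial_h\mathsf F(\xi_u,\lambda)\to\psi(\lambda)=q_d.\tag{19}$$

**Step 2: restricted partition functions.** Let $\tilde H$ be an independent Hamiltonian with mixture $q^2$. For $\sigma\sim G_N$ set
$$\Xi_u(I)=\sum_{x:\,R(x,\sigma)\in I}e^{H_N(x)+\sqrt u\,\tilde H(x)}.$$

We use high-temperature planting [ACO, DS1]. Under the planted law $\mathbb P^{\rm pl}$, the point $\sigma$ is uniform and $H_N(x)$ has its mean shifted by $N\xi(R(x,\sigma))+O(1)$. The true law has density $\mathbb EZ_N/Z_N$ with respect to $\mathbb P^{\rm pl}$. So, for any event $\mathcal A$ and any $\delta>0$,
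$$\mathbb P(\mathcal A)\le\mathbb P(Z_N<e^{-\delta N}\mathbb EZ_N)+e^{\delta N}\mathbb P^{\rm pl}(\mathcal A).$$
Because $\mu=\delta_0$, Gaussian concentration makes the first term exponentially small. Thus events that are exponentially unlikely under $\mathbb P^{\rm pl}$ are also exponentially unlikely under $\mathbb P$.

For $q\in[0,1]$ define
$$V(q)=\mathbb E\log2\cosh\big(\xi'(q)+\sqrt{\xi'(q)}Z\big)+\tfrac12\big(\xi(1)+\xi(q)-(1+q)\xi'(q)\big).$$
This equals $\xi(q)-q\xi'(q)$ plus the value of $\mathcal P(\delta_q)$ with field $\xi'(q)$. Differentiation gives $V'=W'$. So on $[r,1]$, the function $V$ has its unique maximum at $q_d$.

Fix $\delta>0$ and a small $u\ge0$. Outside an event of exponentially small probability,
$$N^{-1}\log\Xi_0(\{q\})\le V(q)+\delta\quad\text{for all }q\in[0,1],\tag{20}$$
$$N^{-1}\log\Xi_u([r,1])\ge V(q_d)+\tfrac u2(1-q_d^2)+o(u)-\delta.\tag{21}$$
It suffices to check these under the planted law, where we may take $\sigma=\mathbf 1$.

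For (20), insert the factor $e^{N\xi'(q)(R(x,\sigma)-q)}$, which equals one on the constraint, and sum over all $x$. Then apply the Parisi formula, Gaussian concentration and a union bound over the possible overlaps.

For (21), use $\xi(R)\ge\xi(q_d)+\lambda(R-q_d)$ on $[0,1]$. This bounds $\Xi_u([r,1])$ below by $e^{N(\xi(q_d)-\lambda q_d)+O(1)}$ times the partition function of the model $(\xi_u,\lambda)$, restricted to magnetization at least $r$. By (19), the magnetization of that model concentrates above $r$. The restriction therefore does not change its free energy, and Step 1 gives (21).

**Step 3: a slow observable.** Let $\langle\cdot\rangle_u$ denote the average with respect to the normalized weights in $\Xi_u([r,1])$. Gaussian integration by parts in $\tilde H$ gives
$$\frac d{du}\,\frac1N\mathbb E\log\Xi_u([r,1])=\tfrac12\big(1-\mathbb E\langle R(x,x')^2\rangle_u\big)+O(1/N).$$

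Fix $\eta>0$. The bounds (20) and (21) also hold in expectation for the restricted free energy on $[r,1]$, which is bounded in $L^2$. Hence, for small $u_0>0$ and all large $N$, there is $u=u_N\in[0,u_0]$ such that
$$\mathbb E\langle R(x,x')^2\rangle_u\le(q_d+\eta)^2.$$
Define the vector $\mathbf m(\sigma)=\langle x\rangle_u$. Then
$$N^{-1}\mathbb E|\mathbf m(\sigma)|^2=\mathbb E\langle R(x,x')\rangle_u\le q_d+\eta.$$

By (9), the perturbation $\sqrt u\,\tilde H$ changes each weight by a factor at most $e^{A\sqrt{u_0}N}$. We take $u_0$ small and use (20), together with (21) at $u=0$. Since $V$ has its unique maximum at $q_d$,
$$\mathbb E\,R(\sigma,\mathbf m(\sigma))\ge q_d-\eta.$$
Moreover, $V(r)<V(q_d)$. So there is $c>0$, independent of $\eta$, such that with probability at least $1-e^{-cN}$,
$$\Xi_u\big([r-2/N,\,r+2/N]\big)\le e^{-cN}\,\Xi_u([r,1]).$$

Flipping one coordinate of $\sigma$ changes the set $\{x:R(x,\sigma)\ge r\}$ only within this boundary layer. Hence the Glauber Dirichlet form of $\mathbf m$, summed over coordinates, satisfies
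$$N^{-1}\mathbb E\,\mathcal E(\mathbf m)\le ANe^{-cN}.$$

Write $\mathbf m=P_{t/2}\mathbf m+(\mathbf m-P_{t/2}\mathbf m)$. Reversibility, Cauchy–Schwarz and the spectral theorem give
$$q_d-\eta\le\sqrt{C_N(t)\,(q_d+\eta)}+\sqrt{At\,Ne^{-cN}}.$$
For $t=t_N\le e^{cN/2}$, let $N\to\infty$ and then $\eta\downarrow0$. This gives $\liminf C_N(t_N)\ge q_d$. ∎

**Proof of Theorem 4.** Put $\rho(s)=s/\psi(s)^{p-1}$. For $q>0$, the quantity $\psi(\xi'(q))-q$ has the same sign as $\beta^2p/2-\rho(\xi'(q))$. Since $p\ge3$, the function $\rho$ tends to infinity at $0$ and at $\infty$.

We show that $\rho$ has only one critical point. Let $w(k)=\operatorname{sech}(\pi k/2)$ and $\bar w(k)=\int_k^\infty w$. Since $w(k+u)\le w(k)w(u)$ for $k,u\ge0$, and $\bar w(0)=1$, we have $\bar w\le w$. Integration by parts in (18) gives
$$e^{s/2}\Big(\frac{\psi(s)}s-(p-1)\psi'(s)\Big)=\frac{e^{s/2}-1}s-\int_0^\infty e^{-sk^2/2}\Big[\frac{(p-1)(1+k^2)}2w(k)-k\bar w(k)\Big]dk.$$
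The bracket is nonnegative, so the right side is strictly increasing in $s$. The left side has the sign of $\rho'$. Thus $\rho$ first strictly decreases and then strictly increases.

It follows that $q=\psi(\xi'(q))$ has no positive root for $\beta<\beta_d$, one for $\beta=\beta_d$, and two for $\beta>\beta_d$. In the last case, $\psi(\xi'(q))>q$ between the two roots.

By (S2), $\mu=\delta_0$ if and only if
$$\int_0^qs^{p-2}\big(\psi(\xi'(s))-s\big)\,ds\le0\quad\text{for all }q\in[0,1].$$
The integral is continuous and increasing in $\beta$, so this holds exactly for $\beta\le\beta_c$. At $\beta_d$ the integral is strictly negative for every $q>0$. Since $\psi(s)\le s$, the integrand is negative near zero, uniformly for bounded $\beta$. By compactness, the condition persists slightly beyond $\beta_d$. Hence $\beta_d<\beta_c$.

If $\beta<\beta_d$, then $q_d=0$ and $\xi''(0)=0$, so Theorem 2 gives part 1. If $\beta_d\le\beta\le\beta_c$, then $q_d$ is the largest root found above. If $\beta>\beta_c$, then $q_d\ge q_*>0$. This gives part 2, and Proposition 7.1 gives part 3. ∎
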